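\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Soluble groups of finite rank:\\ profinite isomorphism and class numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
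\maketitle

\section{Introduction}

The finite images of a finitely presented group can be listed mechanically, but no algorithm tells whether two such lists agree, even when both groups are residually finite \cite{BW}. One therefore looks for classes in which this \emph{profinite isomorphism problem} can be solved, and in which one can go on to find all the groups having prescribed finite images.

The \emph{genus} of a finitely generated residually finite group $G$ is the set of isomorphism classes of finitely generated residually finite groups $H$ with $\widehat H\cong\widehat G$. Its cardinality is the \emph{class number} of $G$. For virtually polycyclic groups, the genus is finite \cite{GPS}, \cite{SW}, isomorphism is decidable \cite{S2}, and Segal has recently proved that profinite isomorphism is decidable \cite{S3}. As he points out there, this leaves open the calculation of the class number. The members of a genus can be produced one after another, but nothing says when the list is complete.

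This paper solves the class number problem, and extends both decision theorems beyond polycyclic groups. Let $\cR$ be the class of finitely generated virtually soluble groups that are linear over $\Q$. For a finitely generated group $G$, each of the following is equivalent to $G\in\cR$ (see \cite{LR} Chapters 5 and 10, \cite{W}, \cite{MS}, \cite{LMS}):
\begin{description}
\item[(a)] $G$ is residually finite and virtually soluble of finite (Pr\"ufer) rank;
\item[(b)] $G$ is virtually a torsion-free soluble minimax group;
\item[(c)] $G$ is residually finite and its finite images have bounded rank;
\item[(d)] $G$ is residually finite and has polynomial subgroup growth.
\end{description}
Besides the virtually polycyclic groups, $\cR$ contains the soluble Baumslag--Solitar groups, Abels' groups, and groups such as $\Z[1/6]\rtimes_{2/3}\Z$ that are not finitely presented. An $\cR$-group may be \emph{given} either by finitely many generating matrices over $\Q$ or, if it has one, by a finite presentation.

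\begin{main}\label{profiso}
The profinite isomorphism problem is decidable for $\cR$-groups. It is also decidable for all finitely presented virtually soluble groups of finite rank, residually finite or not.
\end{main}

\begin{main}\label{iso}
The isomorphism problem is decidable for $\cR$-groups.
\end{main}

\begin{main}\label{genus}
There is an algorithm which, given an $\cR$-group, decides whether its genus is finite, and if so produces exactly one group from each isomorphism class in the genus. In particular, the class number of a virtually polycyclic group is computable from a finite presentation.
\end{main}

In Theorems \ref{profiso} and \ref{iso} it is even enough that one of the two groups lie in $\cR$, the other being any finitely presented residually finite group (Corollary \ref{onesided}). The finiteness test in Theorem \ref{genus} is needed, because the theorem of \cite{GPS} does not extend to $\cR$:

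\begin{main}\label{example}
There is a finitely presented torsion-free metabelian $\cR$-group of Hirsch length $4$ whose genus is infinite.
\end{main}

Metabelian groups of infinite genus were first found by Pickel \cite{P2}; the point here is that the rank is finite.

The proofs owe much to earlier work. From \cite{S3} come the plan for Theorem \ref{profiso}, which is to rigidify a virtually abelian quotient and then appeal to Ax's theorem, and the co-ordinates used for isomorphisms. Proposition \ref{rigid} below extends Proposition 2.2 of that paper, and its arithmetical core goes back to Grunewald and Segal \cite{GS2}. The description of a genus by rational forms and adelic double cosets follows Pickel \cite{P1} and \cite{GPS}. We make it effective by running the finiteness arguments of Borel \cite{B} with an effective form of a theorem of Borel and Harish-Chandra \cite{BH}. Such a form was given by Alp\"oge and Lawrence (\cite{AL}, \S 8.7), using the methods of \cite{GS1}; a proof of the version needed here is included.

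Outside the polycyclic case there is a further difficulty. At finitely many primes $p$, part of the $p$-adic closure of the group is invisible in the profinite completion, and this part need not be defined over $\Q$. It is the cause of infinite genera. It also makes the stabilizers in the isomorphism problem non-compact, without in general making them the $S$-arithmetic groups treated in \cite{GS3}. We deal with them in \S\ref{isosec}, using an upper bound for a class number.

No claim is made about the efficiency of the algorithms. Groups of infinite rank are not treated, nor is the isomorphism problem for groups that are not residually finite.

\section{Strategy of the proofs}

Until \S\ref{pres}, the input groups are given by matrices. Maps are written on the left. Some notation is collected at the end of this section.

Let $Q$ be a finitely generated virtually abelian group, and consider an extension
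\[
1\to\exp\n\to E\to Q\to1,
\]
where $\n$ is a nilpotent Lie algebra of finite dimension $r$ over $\Q$. Since $\exp\n$ acts trivially on the lower central factors of $\n$, the characteristic polynomial of $g\in E$ on $\n$ depends only on the image $q$ of $g$ in $Q$. Call it $f_q$. On an abelian subgroup $Q_0$ of finite index we have
\[
f_q(\lambda)=\prod_{j=1}^r(\lambda-\chi_j(q))
\]
for certain homomorphisms $\chi_j:Q_0\to\overline{\Q}^{\,*}$. We call $E$ an \emph{envelope} over $Q$ if $Q_0$ can be chosen free abelian with $\chi=(\chi_1,\dots,\chi_r)$ injective.

A \emph{lattice} in $E$ is a finitely generated subgroup $G$ that maps onto $Q$ and whose \emph{kernel} $N=G\cap\exp\n$ is Zariski dense in $\exp\n$. Thus $E$ is the group $N^{\Q}G$ of \cite{GPS}, obtained from $G$ by enlarging $N$ to its Mal'cev completion. An isomorphism is \emph{over} $Q$ if it induces the identity on $Q$. Such an isomorphism of lattices extends uniquely to their envelopes.

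\begin{proposition}\label{first}
\emph{(i)} Every $\cR$-group $G$ has a largest virtually nilpotent normal subgroup $F(G)$. For $G,G^\dag\in\cR$ and $e\ge1$, every isomorphism $\widehat G\to\widehat{G^\dag}$ maps $\overline{F(G)^e}$ onto $\overline{F(G^\dag)^e}$.

\emph{(ii)} If $F(G)^e$ is torsion-free and nilpotent, then $G$ is a lattice with kernel $F(G)^e$ in an envelope over $G/F(G)^e$.

\emph{(iii)} Given $G$, by matrices or as a lattice, one can find $e_0$ such that \emph{(ii)} applies to each multiple $e$ of $e_0$, and construct the corresponding envelope.
\end{proposition}

In \S\ref{local} we attach to a lattice $G\le E$ and a prime $p$ a pair of $p$-adic groups $G_p\le E_p$, both mapping onto $Q$. Lattices $G\le E$ and $G^\dag\le E^\dag$ are \emph{locally isomorphic} over $Q$ if, for every $p$, some isomorphism $E_p\to E_p^\dag$ over $Q$ carries $G_p$ to $G_p^\dag$.

\begin{proposition}\label{rigid}
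Let $G,G^\dag$ be lattices with kernels $N,N^\dag$ in envelopes over $Q,Q^\dag$. The following are equivalent:

\emph{(i)} some isomorphism $\widehat G\to\widehat{G^\dag}$ maps $\overline N$ onto $\overline{N^\dag}$;

\emph{(ii)} $G$ and $G^\dag$ become locally isomorphic when $Q$ is identified with $Q^\dag$ by a suitable isomorphism $\theta$.
\end{proposition}

Call an isomorphism $\theta:Q\to Q^\dag$ \emph{admissible} if $f^\dag_{\theta q}=f_q$ for all $q\in Q$. This is so if $\theta$ is induced by an isomorphism of lattices, or is as in (ii).

\begin{lemma}\label{thetas}
Given envelopes over $Q$ and $Q^\dag$, one can find a finite set $\Theta$ of isomorphisms $Q\to Q^\dag$ that contains every admissible one up to inner automorphisms.
\end{lemma}

These three statements are proved in \S\ref{rigsec}. They reduce everything to problems over a fixed $Q$.

\begin{proposition}\label{tests}
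Given two lattices in envelopes over $Q$, one can decide \emph{(i)} whether they are locally isomorphic over $Q$, and \emph{(ii)} whether they are isomorphic over $Q$.
\end{proposition}

\begin{proposition}\label{list}
Given a lattice $G$, let $\mathcal G$ be the set of isomorphism classes over $Q$ of lattices, in arbitrary envelopes over $Q$, that are locally isomorphic to $G$. One can decide whether $\mathcal G$ is finite, and if so find a finite list of lattices representing all its members. If $G$ is virtually polycyclic then $\mathcal G$ is finite.
\end{proposition}

Proposition \ref{tests}(i) is proved in \S\ref{definable}, part (ii) in \S\ref{isosec}, and Proposition \ref{list} in \S\ref{gensec}.

\bigskip

\textbf{Proof of Theorems \ref{profiso} and \ref{iso}.}

\medskip

Apply Proposition \ref{first} to $G$ and $G^\dag$ with the same $e$. Every isomorphism between the groups, or between their completions, then respects the kernels. Inner automorphisms of $Q^\dag$ lift to $G^\dag$. So $G\cong G^\dag$ if and only if the lattices are isomorphic over $Q$ after one of the identifications $\theta\in\Theta$. By Proposition \ref{rigid}, $\widehat G\cong\widehat{G^\dag}$ if and only if they are locally isomorphic after one of these identifications. Proposition \ref{tests} decides both questions. Finite presentations are converted into matrices by Proposition \ref{convert}.

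\bigskip

\textbf{Proof of Theorem \ref{genus}.}

\medskip

Make $G$ a lattice with kernel $N=F(G)^e$. Let $H$ belong to the genus of $G$. Then $H\in\cR$ by (c). By Proposition \ref{first}(i), $F(H)^e$ embeds in $\overline N$, which is torsion-free and nilpotent (Lemma \ref{localglobal}). So $H$ is a lattice with kernel $F(H)^e$, and by Proposition \ref{rigid} it represents a member of $\mathcal G$.

Conversely, let $H$ be a lattice locally isomorphic to $G$. Then $H\in\cR$ (Lemma \ref{localglobal}), and $H$ is in the genus of $G$ by Proposition \ref{rigid}. Moreover $F(H)^e$ has the same closure in $\widehat H$ as the kernel of $H$. It is therefore a dense subgroup of finite index in that kernel, and so equals it. Hence any abstract isomorphism between two such lattices induces an automorphism of $Q$, which is admissible for the envelope of $G$. By Lemma \ref{thetas}, the natural map from $\mathcal G$ onto the genus has finite fibres.

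Proposition \ref{list} now decides whether the genus is finite, and if so lists it. We delete repetitions by the algorithm for Theorem \ref{iso}, which accepts lattices as input. To get matrices for a lattice $H$ on the list, run through the virtually soluble groups generated by finite sets of rational matrices (these can be enumerated, see \S\ref{finding}) until one is isomorphic to $H$.

\bigskip

\emph{Some notation}

\medskip

$G^e$\qquad subgroup generated by the $e$th powers in $G$

$\overline X$\qquad closure of $X$, in the profinite completion unless otherwise stated

$\A$\qquad ring of finite adeles of $\Q$

$X(\Z_p)=X\cap\GL_m(\Z_p)$, for a subvariety $X$ of $\GL_m$; similarly $X(\widehat\Z)$

$\|g\|$\qquad largest absolute value of an entry of $g$ or $g^{-1}$, for $g\in\GL_m(\Q_p)$

$\Omega_M$\qquad set of $g\in\GL_m(\A)$ such that $Mg$ and $Mg^{-1}$ have entries in $\widehat\Z$

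\medskip
`Almost all' means all but finitely many.

\section{Technicalities}

\subsection{Known algorithms}

We use the following results.

\begin{description}
\item[Ax \cite{A}.] One can decide whether a given first-order sentence in the language of valued fields holds in $\Q_p$ for all $p$, and whether it holds for almost all $p$.
\item[Tarski.] The first-order theories of $\R$ and $\mathbb C$ are decidable.
\item[Grunewald--Segal (\cite{GS1}, Algorithm A).] Given a rational representation of $\GL_m$ over $\Q$, two rational vectors and a principal congruence subgroup of $\GL_m(\Z)$, one can decide whether an element of that subgroup carries the first vector to the second, and if so find one.
\item[Masser \cite{M}.] One can compute the group of multiplicative relations among finitely many given non-zero algebraic numbers.
\end{description}

A sentence can specify the residue characteristic. So Ax's theorem also applies to a single prime, or to all primes outside a given finite set, and it finds the set of primes where a sentence fails whenever that set is finite. Routine algorithms for virtually polycyclic groups \cite{BCRS} are used without comment. To find an object \emph{by search} means to test a countable list of candidates in turn, knowing that one will pass.

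If $U$ is a unipotent $\Q$-group, then $U(\Q)$ is dense in $U(\A)$ and $U$ has trivial first Galois cohomology \cite{PR}. Identify $\n$ with $\Q^r$. A Zariski dense subgroup of $\exp\n$ contains $\exp(l\Z^r)$ for some $l\geq 1$ (\cite{S1} Chapter 6). Hence taking closures is an index-preserving bijection from the Zariski dense subgroups of $\exp\n$ to the open subgroups of $\exp(\n\otimes\A)$. Such an open subgroup is a union of pronilpotent groups, so it is the restricted product of its $p$-components.

\subsection{Co-ordinates}\label{coords}

Fix a finite presentation $\langle x_1,\dots,x_d;\cW_Q\rangle$ of $Q$ and lifts $g_i\in E$ of the $x_i$. Then $E$ is generated by $\exp\n$ and the $g_i$, subject to relations
\begin{equation}\label{ext}
g_i\exp(z)g_i^{-1}=\exp(\alpha_iz),\qquad w(g_1,\dots,g_d)=b_w\quad(w\in\cW_Q),
\end{equation}
with $\alpha_i\in\Aut(\n)$ and $b_w\in\exp\n$. An envelope is given by these data and the structure constants of $\n$. For a field $k\supseteq\Q$, the same relations define an extension $E(k)$ with kernel $\exp(\n\otimes k)$ and quotient $Q$.

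The lattices in $E$ are the subgroups generated by lifts of the $x_i$ together with a finite subset of $\exp\n$ whose logarithms span $\n$. So they can be enumerated. The kernel is the normal closure of that subset and the values of the $w\in\cW_Q$ at the chosen lifts.

Isomorphisms $E(k)\to E^\dag(k)$ over $Q$ are required to be $k$-linear on the Lie algebras. As in \cite{S3}, one is specified by a Lie algebra isomorphism $\phi$ and elements $v_i\in\exp(\n^\dag\otimes k)$, with $g_i\mapsto v_ig_i^\dag$. Preservation of (\ref{ext}) is a finite set of polynomial conditions. So these isomorphisms are the $k$-points of an explicit affine $\Q$-variety $\Iso(E,E^\dag)$, and $A=\Iso(E,E)$ is an algebraic group.

Let $\mathcal U$ be the enveloping algebra of $\n$ modulo the $(r+1)$th power of its augmentation ideal. It is finite-dimensional and contains $\n$ and $\exp\n$ (Birkhoff's embedding). Put $W(E)=\mathcal U^{d+1}$, of dimension $m$ say. The rule
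\[
(u_0,u_1,\dots,u_d)\mapsto(\phi(u_0),\phi(u_1)v_1,\dots,\phi(u_d)v_d)
\]
represents isomorphisms faithfully, and compatibly with composition, by linear maps $W(E)\to W(E^\dag)$. After choosing bases, $A$ is thus a closed $\Q$-subgroup of $\GL_m$, and $\Iso(E,E^\dag)$ is either empty or a coset $xA\subseteq\GL_m$ defined over $\Q$.

\subsection{Local lattices}\label{local}

Put $\n_p=\n\otimes\Q_p$. For $t\in E$, let $\n_p(t)$ be the largest $t$-invariant subspace of $\n_p$ on which all eigenvalues of $t$ have absolute value less than $1$. It is a subalgebra, and $t^jzt^{-j}\to1$ as $j\to\infty$, uniformly for $z$ in compact subsets of $\exp\n_p(t)$. The subalgebra generated by $\n_p(t)$ and $\n_p(t^{-1})$ is normalized by the part of $\n_p$ on which $t$ has unit eigenvalues, so it is an ideal.

Let $\dd_p$ be the sum of these ideals as $t$ ranges over a lattice $G$. It is the smallest $E$-invariant ideal modulo which all elements of $E$ have unit eigenvalues. In particular it is independent of $G$, and is respected by isomorphisms over $\Q_p$. The group $D_p=\exp\dd_p$ is generated by the subgroups $\exp\n_p(t)$, $t\in G$, by the Mal'cev correspondence. Consequently
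\begin{equation}\label{contract}
\text{every open subgroup of $\exp\n_p$ normalized by $G$ contains $D_p$.}
\end{equation}
The set $S$ of primes with $\dd_p\ne0$ consists of those at which some $\chi_j(q)$ is not a unit. It is finite and computable.

Define $E_p=E(\Q_p)/D_p$. Isomorphisms over $Q$ between such groups are understood as in \S\ref{coords}, with $\n_p/\dd_p$ for the Lie algebra. The automorphisms over $Q$ form the group $\Aut_Q(E_p)$ of $\Q_p$-points of a linear algebraic group, to which $A$ maps algebraically.

A \emph{local lattice} is a subgroup of $E_p$ that maps onto $Q$ with kernel compact and open in $\exp(\n_p/\dd_p)$. Its stabilizer in $\Aut_Q(E_p)$ is compact and open: when the lifts $g_i$ are taken inside it, the conditions are that $\phi$ preserve the kernel and that the $v_i$ lie in the kernel. For almost all $p$, the group $\langle\exp\Z_p^r,g_1,\dots,g_d\rangle$ is a local lattice with kernel $\exp\Z_p^r$, which we call \emph{standard}.

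For a lattice $G$ with kernel $N$, let $N_p$ be the closure of the image of $N$ in $\exp(\n_p/\dd_p)$, and let $G_p$ be the product of $N_p$ and the image of $G$.

\begin{lemma}\label{localglobal}
\emph{(i)} The map $G\mapsto(G_p)$ is a bijection from the lattices in $E$ to the families of local lattices that are standard for almost all $p$.

\emph{(ii)} The closure of $N$ in $\widehat G$ is $\widehat N=\prod_pN_p$. The preimage of $Q\le\widehat Q$ in $\widehat G$ is the fibre product $\Pi$ of all the $G_p$ over $Q$, and $\widehat G$ is the inverse limit of the profinite completions of the groups $\Pi/\overline{N^l}$, $l\geq1$. Also $G\in\cR$.
\end{lemma}

\begin{proof}
(i) The preimage of $Q_0$ in $G$ is finitely generated. Over a finite extension of $\Q_p$ it acts on $\n_p/\dd_p$ by triangular matrices with unit diagonal entries. Conjugation by a diagonal matrix makes its generators integral, so $G$ acts as a bounded group. As $N$ is generated by finitely many $G$-conjugacy classes, $N_p$ is topologically generated by a bounded subset of a unipotent group, and is compact. It is open because $N$ contains some $\exp(l\Z^r)$. This inclusion and the finite generation of $G$ show that $G_p$ is standard for almost all $p$.

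By (\ref{contract}), the adelic closure of $N$ is the full preimage of $\prod N_p$. So $N$ consists of the elements of $\exp\n$ that map into every $N_p$, and hence $G$ consists of the elements of $E$ that map into every $G_p$.

Given a family $(\Lambda_p)$ as in the statement, let $H$ be the group of elements of $E$ that map into every $\Lambda_p$. By adelic density, applied in each coset of $\exp\n$, the group $H$ maps onto $Q$, and $H\cap\exp\n$ is Zariski dense and has dense image in the kernel of each $\Lambda_p$. So $H$ contains a lattice $G$. We have $G_p\le\Lambda_p$, with finite index for all $p$ and equality for almost all. Adjoining finitely many elements of $H$ gives equality everywhere.

(ii) The subgroups of finite index in $N$ correspond to the open subgroups of finite index in its adelic closure. These contain the radicable groups $D_p$, so $\widehat N=\prod N_p$. Each $N^l$ has finite index in $N$, and $G/N^l$ is virtually polycyclic, hence residually finite. So $\widehat N$ embeds in $\widehat G$, with quotient $\widehat Q$. Since $\Pi/\overline{N^l}=G/N^l$, the statements about $\Pi$ follow. Finally $N$ embeds in $N_p$ for $p\notin S$, so $G$ is residually finite and satisfies (a).
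\end{proof}

Let $G\le E$ and $G^\dag\le E^\dag$ be lattices, and put $X=\Iso(E,E^\dag)$. An isomorphism respects the standard local lattices exactly when $\phi^{\pm1}$ and the $\log v_i$ are integral. As $X\to\GL_m$ is a closed embedding over $\Q$, it follows that
\begin{equation}\label{integral}
\{x\in X(\Q_p):xG_p=G_p^\dag\}=X(\Z_p)\quad\text{for almost all }p.
\end{equation}
So each $x\in X(\A)$ defines a lattice $xG\le E^\dag$, with $(xG)_p=x_pG_p$. The stabilizer of $G$ in $A(\A)$ is open.

\subsection{Definability}\label{definable}

A single formula defines $\dd_p$ for all $p$. Indeed, $\dd_p$ is the smallest ideal invariant under the $\alpha_i$ modulo which fixed lifts of a basis of $Q_0$, and their inverses, have integral characteristic polynomials. We can therefore quantify over isomorphisms $E_p\to E_p^\dag$, representing $\phi$ and the $v_i$ by a matrix and vectors that satisfy the required equations modulo $\dd_p^\dag$.

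\begin{lemma}\label{formula}
Let $G$ be a given lattice, and let $L\le N$ be the normal closure in $G$ of a given finite set. One can find a finite set $B\subseteq L$ with $\overline{\langle B\rangle}=\overline L$ in $\widehat N$, and a formula that defines the $p$-component $L_p$ of $\overline L$ for every $p$.
\end{lemma}

\begin{proof}
For a finite $B\subseteq L$, list the left-normed commutators $c_1,\dots,c_l$ of weight at most $r$ in the elements of $B$, in order of weight. Every element of $\langle B\rangle$ has the form $c_1^{z_1}\cdots c_l^{z_l}$ with $z_j\in\Z$. This expression is polynomial in the $z_j$, and its values on $\Z_p^l$ form the $p$-adic closure of $\langle B\rangle$. So this closure is defined by a formula independent of $p$.

Start with the given set. Adjoin its conjugates one at a time until, for every $p$, the closure is normalized modulo $D_p$ by the generators of $G$. Ax's theorem tests this condition, and when it holds the closure maps onto $L_p$.

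The process stops. Once $\langle B\rangle$ has the same Zariski closure as $L$, its $p$-adic closure is $\exp(\Z_p^r\cap\Q_p\log L)=L_p$ for almost all $p$. At the remaining primes, $N_p$ satisfies the ascending chain condition on closed subgroups.
\end{proof}

Taking $L=N$, we see that `$G_p=H_p$', `$xG_p=G_p^\dag$' and `some isomorphism $E_p\to E_p^\dag$ carries $G_p$ to $G_p^\dag$' are expressed by formulae independent of $p$. \emph{This proves Proposition \ref{tests}(i).} It also shows that we can \emph{patch} effectively. Given a lattice $H$, and lattices $H^{(p)}$ for finitely many primes $p$, Lemma \ref{localglobal} provides a lattice that agrees with $H^{(p)}$ at each of these $p$ and with $H$ elsewhere. We find it by search.

\section{Rigidity}\label{rigsec}

\subsection{Congruences}

Let $\Delta$ be a finitely generated subgroup of $k^*$, where $k$ is a number field. For almost all primes $\p$ of $k$, reduction modulo $\p$ extends continuously to $\widehat\Delta$. The following is a variant of the theorem of \cite{GS2}.

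\begin{lemma}\label{kummer}
Let $\xi,\delta_1,\dots,\delta_l\in\widehat\Delta$. If for almost every $\p$ there is an $i$ with $\xi\equiv\delta_i\pmod\p$, then $\xi=\delta_i$ for some $i$.
\end{lemma}

\begin{proof}
Suppose that all the $w_i=\xi\delta_i^{-1}$ are non-trivial. We find infinitely many $\p$ modulo which they all remain so. Those of finite order are roots of unity, which are non-trivial modulo almost all $\p$. Replacing the others by a power, we may assume that $\Delta$ is free abelian.

There is an integer $C\geq 1$ such that for every $n$ the cokernel of the Kummer map
\[
\mathrm{Gal}\big(k(\mu_n,\Delta^{1/n})/k(\mu_n)\big)\to\mathrm{Hom}(\Delta,\mu_n)
\]
has order dividing $C$ (\cite{PS}, Theorem 3.1). The homomorphisms $f:\Delta\to\Z$ whose continuous extension $\widehat\Delta\to\widehat\Z$ kills $w_i$ form a subgroup of smaller rank in $\mathrm{Hom}(\Delta,\Z)$. So we may choose $f$, and then $n$, with $Cf(w_i)\not\equiv0\pmod n$ for all $i$.

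Let $\zeta$ generate $\mu_n$, and let $\sigma$ have Kummer character $\zeta^{Cf}$. By Chebotarev's theorem, infinitely many $\p$ lie below a prime $\mathfrak P$ with Frobenius $\sigma$. For these,
\[
\delta^{(\mathrm N\p-1)/n}\equiv\zeta^{Cf(\delta)}\pmod{\mathfrak P}
\]
for $\delta\in\Delta$, and by continuity for $\delta\in\widehat\Delta$. Hence no $w_i$ is $1$ modulo $\p$.
\end{proof}

Let $G$ be a lattice, and take $\Delta$ to contain the values of the $\chi_j$. Then $\chi$ extends to an injection $\widehat{Q_0}\to\widehat\Delta^r$, and the preimage of $\Delta^r$ is $Q_0$, since subgroups of $\Delta^r$ are closed in its profinite topology. For almost all $p$, the group $\widehat G$ acts continuously on $\log N_p=\Z_p^r$. If $g\in\widehat G$ has image $q\in\widehat{Q_0}$, then by continuity
\begin{equation}\label{charpoly}
\det(\lambda-g\mid\log N_p)\equiv\prod_j(\lambda-\chi_j(q))\pmod\p\qquad(\p\mid p).
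\end{equation}

\begin{proof}[Proof of Proposition \ref{rigid}]
Local isomorphisms combine to give an isomorphism $\Pi\to\Pi^\dag$, so (ii) implies (i) by Lemma \ref{localglobal}.

Assume (i), and let $\theta:\widehat Q\to\widehat{Q^\dag}$ be the induced map. Choose $l$ so that $Q_0=Q^l$ and $Q_0^\dag=(Q^\dag)^l$ are free abelian with $\chi$ and $\chi^\dag$ injective. Then $\theta\widehat{Q_0}=\widehat{Q_0^\dag}$. Let $\Delta$ contain the values of both sets of characters.

The isomorphism $N_p\to N_p^\dag$ is linear on logarithms, and so preserves characteristic polynomials. For $q\in Q_0$, it follows from (\ref{charpoly}) that modulo almost every $\p$ the element $\chi_j^\dag(\theta q)$ is congruent to one of the $\chi_i(q)$. Lemma \ref{kummer} gives $\chi_j^\dag(\theta q)\in\Delta$ for all $j$, whence $\theta q\in Q_0^\dag$. By symmetry $\theta Q_0=Q_0^\dag$.

We finish as in \cite{S3}, \S4.3. Both $\theta Q/Q_0^\dag$ and $Q^\dag/Q_0^\dag$ are finite complements to $\widehat{Q_0^\dag}/Q_0^\dag$ in $\widehat{Q^\dag}/Q_0^\dag$. They are conjugate, because $\widehat\Z/\Z$ is uniquely divisible. After an inner automorphism we therefore have $\theta Q=Q^\dag$, and the given isomorphism maps $\Pi$ onto $\Pi^\dag$. Factoring out the components of $\widehat N$ at primes other than $p$ gives an isomorphism $G_p\to G_p^\dag$. This is continuous on $N_p$, so it extends to $E_p\to E_p^\dag$.
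\end{proof}

\begin{proof}[Proof of Lemma \ref{thetas}]
Choose $Q_0$ and $Q_0^\dag$ as in the last proof. If $\theta$ is admissible and $q\in Q_0$, each co-ordinate of $\chi^\dag(\theta q)$ is a root of $f_q$. Applying this to a basis of $Q_0$ leaves finitely many possibilities for $\theta|_{Q_0}$, which can be found by computing multiplicative relations. There are finitely many isomorphisms $Q/Q_0\to Q^\dag/Q_0^\dag$.

Fix one isomorphism of each kind. Write $\theta x_i=z_iy_i$, with $y_i$ fixed in the prescribed coset and $z_i\in Q_0^\dag$ unknown. The relations of $Q$ and the prescribed values on a basis of $Q_0$ give linear equations over $\Z$ for the $z_i$. The solutions, if any, form a coset of $Z^1(Q/Q_0,Q_0^\dag)$, and adding a coboundary changes $\theta$ by an inner automorphism. As $H^1(Q/Q_0,Q_0^\dag)$ is finite, linear algebra yields finitely many representatives.
\end{proof}

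\subsection{Finding envelopes}\label{finding}

Here we prove Proposition \ref{first}.

\medskip

\emph{Step 1: some envelope.} Let $G\le\GL_n(\Z[1/s])$ be finitely generated. If $G$ is virtually soluble, its Zariski identity component is triangularizable over $\overline\Q$. This component is closed of finite index in the congruence topology, so it contains a principal congruence subgroup $G_1$ of $G$, whose level we take prime to $s$ and divisible by an odd prime. Generators of congruence subgroups can be computed and tested for simultaneous triangularizability. So a triangularizable $G_1$ is found by search, and the search succeeds exactly when $G$ is virtually soluble. The condition on the level ensures that the eigenvalues of elements of $G_1$ generate a torsion-free group.

The unipotent elements of $G_1$ form a normal subgroup $G_u$ of $G$, and $G_1/G_u$ is free abelian. The multiplicative relations among diagonal entries give a presentation of $G/G_u$, hence normal generators of $G_u$, and hence its rational Lie algebra $\mathfrak u$. Let $N$ consist of the elements of $G_1$ that act unipotently on $\mathfrak u$. It is normal in $G$ and torsion-free. It is nilpotent, because it acts unipotently on $\mathfrak u$ and $N/G_u$ is abelian. The diagonal characters of $G_1$ on $\mathfrak u$ embed $G_1/N$ in a torsion-free abelian group. So, as before, we obtain a presentation of $Q=G/N$ and normal generators of $N$.

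On a nilpotent linear group, taking unipotent Jordan components $x\mapsto x_u$ is a homomorphism (\cite{S1} Chapter 7). Thus $x\mapsto(xG_u,x_u)$ embeds $N$, equivariantly for $G$, in the product of $(N/G_u)\otimes\Q$ and a unipotent subgroup of $\GL_n(\Q)$. The Lie algebra $\n$ of $N$ is the smallest $G$-invariant subalgebra containing the logarithms of the normal generators. This makes the data (\ref{ext}) for $E=N^\Q G$ explicit. As $\mathfrak u\subseteq\n$, the map $\chi$ is injective on $Q_0=G_1/N$, so $E$ is an envelope.

\medskip

\emph{Step 2: the subgroup $F(G)$.} Let $G$ be any lattice, and take $Q_0$ normal in $Q$. The group $C=\mathrm C_Q(Q_0)$ is centre-by-finite. So its torsion elements form a finite subgroup $\tau$, and $C/\tau$ is free abelian.

Let $J$ be a virtually nilpotent normal subgroup of $\widehat G$. Its Fitting subgroup $J_1$ is nilpotent, of finite index in $J$, and normal in $\widehat G$. Hence $J_1\widehat N$ is nilpotent, and $J_1$ acts unipotently on each $\log N_p$. By (\ref{charpoly}) and Lemma \ref{kummer}, the image of $J_1$ in $\widehat Q$ meets $\widehat{Q_0}$ trivially. So the image of $J$ is a finite normal subgroup of $\widehat Q$. It centralizes $\widehat{Q_0}$, and therefore lies in the torsion subgroup of $\overline C$, which is $\tau$.

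It follows that $F(G)$ is the preimage of $\tau$ in $G$, and that $\overline{F(G)}$ is the largest virtually nilpotent normal subgroup of $\widehat G$. The $e$th powers in $\overline{F(G)}$ topologically generate $\overline{F(G)^e}$, so (i) holds. Since $F(G)^e$ is commensurable with $N$, (ii) holds too, with the same Lie algebra and the same action of $G$.

\medskip

\emph{Step 3: changing the kernel.} Put $e_0=|\tau|$ and let $e_0\mid e$, so that $F(G)^e\le N$. Take a finite subset of $N$ whose logarithms span $\n$, and let $L\le F(G)^e$ be the normal closure in $G$ of the $e$th powers of its elements. By (\ref{contract}), $|N:L|=\prod_p|N_p:L_p|$, which is finite. Lemma \ref{formula} supplies generators of $N$ modulo $L$ and, with Ax's theorem, a membership test for $L$. So we can compute the finite group $N/L$ with its $G$-action, then a presentation of $G/L$, and then one of its quotient $G/F(G)^e$. Evaluating the new relators in $G$ gives the new data (\ref{ext}). This proves (iii).

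\section{Effective reduction theory}\label{reduction}

A \emph{tensor space} $V$ will mean a finite direct sum of tensor products of copies of the standard $\GL_m$-module and its dual. Its obvious basis consists of weight vectors and defines an invariant integral structure. Every rational representation embeds in a tensor space.

Let $A\le\GL_m$ be a given $\Q$-group, possibly disconnected. It has a Levi decomposition $A=U\rtimes R$ over $\Q$, with $U$ unipotent and $R$ reductive. By \cite{BH}, Theorem 3.8, $R$ is the stabilizer in $\GL_m$ of a vector $v\in V(\Z)$, in some tensor space, whose orbit $Y$ is closed. Conversely, the stabilizer of a point with closed orbit is reductive. The required properties of $U$, $V$ and $v$ can be tested by Tarski's theorem, so we find them by search. For $y\in Y(\Q)$ put
\[
X_y=\{g\in\GL_m:gv=y\}.
\]

\begin{lemma}\label{BHC}
Given $M\ge1$, one can find a finite set $\cY_M\subseteq Y(\Q)$ that meets every $\GL_m(\Z)$-orbit in $Y\cap M^{-1}V(\Z)$.
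\end{lemma}

\begin{proof}
The argument is that of \cite{BH}, with the constants supplied by Tarski's theorem as in \cite{GS1} and \cite{AL}. Replacing $Y$ by $MY$, we may assume that $M=1$.

Let $\mathfrak S$ be the Siegel set of products $kan$, where $k$ is orthogonal, $a$ is positive diagonal with $a_i\le2a_{i+1}$, and $n$ is upper unitriangular with entries of absolute value at most $1$. Then $\GL_m(\R)=\mathfrak S\,\GL_m(\Z)$, and $an^{-1}a^{-1}$ and $a^2na^{-2}$ are bounded on $\mathfrak S$. For $w\in Y(\R)$, let $Z_w$ be the set of $y\in\mathfrak S^{-1}w$ whose non-zero co-ordinates all have absolute value at least $1$.

The set $Y(\R)$ consists of finitely many $\GL_m(\R)$-orbits, all closed. Each contains a point $w$ whose stabilizer is invariant under $\vartheta:g\mapsto{}^tg^{-1}$ (\cite{BH}, \S\S1--2). We claim that $Z_w$ is bounded for such a $w$.

Let $y=(kan)^{-1}w\in Z_w$. Then $ay=(an^{-1}a^{-1})k^{-1}w$ is bounded. In absolute value, each co-ordinate of $a^2y$ is at most the square of the corresponding one of $ay$, so $a^2y$ is bounded. The rule $gw\mapsto\vartheta(g)w$ defines a homeomorphism of the orbit of $w$, and it sends $y$ to
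\[
\vartheta(n^{-1})ak^{-1}w=\vartheta(n^{-1})\,(a^2na^{-2})\,a^2y .
\]
This is bounded, so it stays in a compact subset of the closed orbit. The same is then true of $y$, which proves the claim.

Thus for some integer $C$ the following first-order sentence holds in $\R$: every $\GL_m(\R)$-orbit in $Y(\R)$ contains a point $w$ such that all co-ordinates on $Z_w$ have absolute value at most $C$. Find such a $C$ by search. If $z\in Y\cap V(\Z)$, write the corresponding $w$ as $s\gamma z$, with $s\in\mathfrak S$ and $\gamma\in\GL_m(\Z)$. Then $\gamma z\in Z_w$. So the integral points of $Y$ with co-ordinates bounded by $C$ form a suitable set.
\end{proof}

\begin{lemma}\label{adelic}
\emph{(i)} $A(\A)=U(\Q)R(\A)K$ for every open subgroup $K$ of $A(\A)$.

\emph{(ii)} Each $\rho\in R(\A)$ equals $\gamma^{-1}k$ for some $y\in\cY_1$, $\gamma\in X_y(\Q)$ and $k\in X_y(\widehat\Z)$.

\emph{(iii)} If $K_0=\{a\in A(\widehat\Z):a\equiv1\bmod M\}$, then
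\[
|A(\Q)\backslash A(\A)/K_0|\le h:=|\cY_1|\cdot|\GL_m(\Z/M\Z)|.
\]
\end{lemma}

\begin{proof}
Write $a\in A(\A)$ as $u\rho$, with $u\in U(\A)$ and $\rho\in R(\A)$. By density, $u\in U(\Q)\rho K\rho^{-1}$, which gives (i).

Since $\GL_m(\A)=\GL_m(\Q)\GL_m(\widehat\Z)$, we can write $\rho=\gamma^{-1}k$ with $\gamma\in\GL_m(\Q)$ and $k\in\GL_m(\widehat\Z)$. Then $y=\gamma v=kv$ lies in $V(\Q)\cap V(\widehat\Z)=V(\Z)$. Multiplying $\gamma$ and $k$ on the left by an element of $\GL_m(\Z)$ puts $y$ in $\cY_1$, which gives (ii).

If $\rho'=\gamma'^{-1}k'$ yields the same $y$, then $\rho'=(\gamma'^{-1}\gamma)\rho(k^{-1}k')\in R(\Q)\rho R(\widehat\Z)$. With (i), this gives (iii).
\end{proof}

\section{Bounding denominators}\label{isosec}

Here we prove Proposition \ref{tests}(ii). Let $G\le E$ and $G^\dag\le E^\dag$ be the given lattices. Put $X=\Iso(E,E^\dag)$ and $A=\Iso(E,E)=U\rtimes R$, and let
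\[
K_p=\{a\in A(\Q_p):aG_p=G_p\},\qquad\Xi_p=\{x\in X(\Q_p):xG_p=G_p^\dag\}.
\]
By Lemma \ref{localglobal}, we must decide whether some $x\in X(\Q)$ lies in every $\Xi_p$; call such an $x$ a \emph{solution}. For $p\in S$ the group $K_p$ need not be compact. The next lemma is the substitute for compactness.

\begin{lemma}\label{descent}
Fix $p$. Every $g\in K_p$ with $\|g\|$ sufficiently large can be written as $ug'g''$, where $u\in U(\Q_p)$, $g',g''\in K_p$ and $\|g'\|,\|g''\|<\|g\|$.
\end{lemma}

\begin{proof}
Let $Z$ be the kernel of the action of $A$ on $E_p$, a normal algebraic subgroup defined over $\Q_p$. The map $A(\Q_p)\to\Aut_Q(E_p)$ is open onto its image, which is closed. As $G_p$ has compact stabilizer in $\Aut_Q(E_p)$, the quotient $K_p/Z(\Q_p)$ is compact.

The unipotent radical of $Z$ lies in $U$. Apply the Cartan decomposition (\cite{T}, \S3.3) to a Levi subgroup of $Z$. We obtain a $\Q_p$-split torus $T\le Z$ and a compact set $C\subseteq K_p$ such that each $g\in K_p$ has the form
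\[
g=uctc',\qquad u\in U(\Q_p),\quad c,c'\in C,\quad t\in T(\Q_p).
\]
Write $\ll$ for an inequality up to a constant factor independent of $g$. Since $T$ is diagonalizable, $\|t\|$ is comparable with the largest absolute value of an eigenvalue of $t^{\pm1}$. These eigenvalues can be read on the sum of the composition factors of the $A$-module $\Q_p^m$. There $u$ acts trivially, so $t$ acts as $c^{-1}gc'^{-1}$. Hence $\|t\|\ll\|g\|$.

The squares have finite index in $T(\Q_p)$, so $t=s^2f$ with $s\in T(\Q_p)$ and $f$ in a fixed finite set. Put $g'=cs$ and $g''=sfc'$. Then $\|g'\|,\|g''\|\ll\|s\|\ll\|g\|^{1/2}$, and the lemma follows.
\end{proof}

First decide, by Ax's theorem, whether every $\Xi_p$ is non-empty. If not, there is no solution. Otherwise find by search an integer $M\ge1$ such that for every $p$:
\begin{description}
\item[(1)] $\Xi_p$ contains an element $x$ with $\|x\|\le|M|_p^{-1}$;
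\item[(2)] every $a\in A(\Z_p)$ with $a\equiv1\bmod M$ lies in $K_p$;
\item[(3)] every $g\in K_p$ with $\|g\|>|M|_p^{-1}$ factorizes as in Lemma \ref{descent}.
\end{description}
For each $M$ these conditions form a single sentence. They hold for some $M$: by (\ref{integral}), almost all primes impose no restriction, and at each of the others it suffices that $M$ be divisible by a high power of $p$.

Let $K$ be the stabilizer of $G$ in $A(\A)$, and put $\Gamma=K\cap A(\Q)$ and $\Sigma=K\cap\Omega_M$. Take $K_0$ and $h$ from Lemma \ref{adelic}(iii). By (2), $K_0\le K$, so $1\in\Sigma=\Sigma^{-1}=\Sigma K_0$.

\begin{lemma}\label{diameter}
$K=\Sigma^h\Gamma$, where $\Sigma^h$ is the set of products of $h$ elements of $\Sigma$.
\end{lemma}

\begin{proof}
Each element of $K$ is a product of an element of $\Sigma$ and elements of finitely many $K_p$. By (3) and induction on the norm, $\Sigma$ therefore generates $K$ modulo the normal subgroup $K\cap U(\A)$. That subgroup lies in $\Gamma K_0$, by the density of $U(\Q)$ in $U(\A)$. So $K$ is the union of the chain
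\[
\Gamma\Sigma\subseteq\Gamma\Sigma^2\subseteq\cdots.
\]
Each term is a union of double cosets $\Gamma kK_0$. There are at most $h$ of these, because $\Gamma\backslash K/K_0$ injects into $A(\Q)\backslash A(\A)/K_0$. The chain is constant as soon as two consecutive terms agree. Hence $K=\Gamma\Sigma^h$, and we take inverses.
\end{proof}

By (1) there is an $x_0\in\Omega_M$ whose $p$-component lies in $\Xi_p$ for all $p$. If $x$ is a solution then $x_0^{-1}x\in K$, so $x\in x_0\Sigma^h\gamma$ for some $\gamma\in\Gamma$. Thus $x\gamma^{-1}$ is a solution lying in $\Omega_{M'}$, where $M'=M^{h+1}$.

Let $\Gamma(M)$ be the principal congruence subgroup of level $M$ in $\GL_m(\Z)$. The set $\GL_m(\Q)\cap\Omega_{M'}$ is a finite union of cosets $\beta\Gamma(M)$, which we can list. By (2), if one point of $X\cap\beta\Gamma(M)$ is a solution then all are. It remains to decide whether this set is empty, and if it is not, to find one of its points and test it.

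By Chevalley's theorem, $A$ is the stabilizer of a rational line in a tensor space, which we find by search. The elements of $\beta^{-1}X$ all carry it to the same line, again rational. Let $a$ and $b$ be primitive integral vectors on the two lines. For $g\in\Gamma(M)$ we have $\beta g\in X$ if and only if $ga=\pm b$. The algorithm of Grunewald and Segal finishes the proof.

\section{Counting the genus}\label{gensec}

\subsection{Forms and adelic orbits}

Let $E$ be a given envelope, and apply \S\ref{reduction} to $A=\Iso(E,E)$.

\begin{lemma}\label{twist}
Given $y\in Y(\Q)$, one can construct an envelope $E^y$ over $Q$ and a basis of $W(E^y)$ such that $X_y\subseteq\Iso(E,E^y)$. This property determines $E^y$ up to isomorphism over $Q$.
\end{lemma}

\begin{proof}
Find a Galois number field $k$ and $g\in X_y(k)$. Use the cocycle $c_\sigma=g^{-1}\sigma(g)\in R(k)$ to twist the Galois action on $E(k)$, and let $E^y$ be the group of fixed points. The fixed vectors in $\n\otimes k$ make up a $\Q$-form of this Lie algebra. The group $E^y$ maps onto $Q$ because unipotent groups have trivial cohomology. It has the same polynomials $f_q$ as $E$, so it is an envelope. A basis of its Lie algebra and lifts of the $x_i$ are found by search.

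The resulting isomorphism $f:E(k)\to E^y(k)$ satisfies $f^{-1}\sigma(f)=c_\sigma$. So the matrix $fg^{-1}$ is rational, and a change of basis makes $f=g$. Then $X_y=gR\subseteq\Iso(E,E^y)$. If $E^\dag$ has the same property, the identity matrix $gg^{-1}$ is a rational point of $\Iso(E^y,E^\dag)$.
\end{proof}

\begin{lemma}\label{forms}
Given a lattice $G\le E$, one can find finitely many envelopes such that every lattice locally isomorphic to $G$ is isomorphic over $Q$ to a lattice in one of them.
\end{lemma}

\begin{proof}
The set $H^1(\Q_p,R)$ is finite \cite{BS}, so $\GL_m(\Q_p)$ has finitely many orbits on $Y(\Q_p)$. By Ax's theorem we can therefore find $M$ such that, for each $p\in S$, all these orbits meet $M^{-1}V(\Z_p)$. We show that the $E^y$ with $y\in\cY_M$ will do.

Let $G^\dag\le E^\dag$ be locally isomorphic to $G$, and put $X=\Iso(E,E^\dag)$. Comparing dimensions, first at a large prime and then at each prime, shows that $\dim\n^\dag=r$ and that $E^\dag$ has the same set $S$. So $X(\Q_p)\ne\varnothing$ for $p\notin S$. By (\ref{integral}), $X$ has a point over the ring $\A^S$ of finite adeles away from $S$.

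Every twist of $U$ has trivial cohomology, so $H^1(\Q,R)\to H^1(\Q,A)$ is onto. Hence some $g\in X(\overline\Q)$ has $g^{-1}\sigma(g)\in R$ for all $\sigma$. Then $y=gv$ is rational and $X_y=gR\subseteq X$. Multiplication $X_y\times U\to X$ is an isomorphism of $\Q$-varieties, so $X_y$ also has a point over $\A^S$.

With the choice of $M$, this gives $z\in\GL_m(\A)$ such that $zy\in M^{-1}V(\widehat\Z)$. Write $z=k\gamma$ with $k\in\GL_m(\widehat\Z)$ and $\gamma\in\GL_m(\Q)$. Then $\gamma y\in M^{-1}V(\Z)$, and we may arrange that $\gamma y\in\cY_M$. Changing the basis of $W(E^\dag)$ by $\gamma$ and applying Lemma \ref{twist}, we get $E^\dag\cong E^{\gamma y}$.
\end{proof}

\begin{lemma}\label{orbit}
Given a lattice $G\le E$, one can find finitely many lattices, all locally isomorphic to $G$, such that each $aG$ with $a\in A(\A)$ is isomorphic over $Q$ to one of them.
\end{lemma}

\begin{proof}
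By Lemma \ref{adelic}(i) we may take $a\in R(\A)$. Write $a=\gamma^{-1}k$ as in part (ii) of that lemma. The rational isomorphism $\gamma:E\to E^y$ carries $aG$ to $kG$. So it suffices to list, for each $y\in\cY_1$, the lattices $H\le E^y$ with
\[
H_p\in X_y(\Z_p)G_p\quad\text{for all }p.
\]
Discard $y$ if some $X_y(\Z_p)$ is empty. Otherwise pick any lattice $H^0\le E^y$. By (\ref{integral}), $X_y(\Z_p)G_p=\{H^0_p\}$ outside a finite set of primes, which Ax's theorem finds. At each exceptional prime, $X_y(\Z_p)G_p$ is finite, since $X_y(\Z_p)$ is compact and $G_p$ has open stabilizer. By Lemma \ref{localglobal}, its members are $p$-components of lattices. Search for a finite set of lattices whose $p$-components are exactly these members, a first-order condition. Finally, patch in all possible ways.
\end{proof}

\subsection{The algorithm}

We can now prove Proposition \ref{list}. Carry out the following steps for each envelope $E^\dag$ provided by Lemma \ref{forms}, writing $A^\dag=\Iso(E^\dag,E^\dag)$.

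\medskip

\emph{Step 1.} Pick any lattice $H^0\le E^\dag$, and consider the sentence saying that some isomorphism $E_p\to E_p^\dag$ carries $G_p$ to $H_p^0$. If it fails for infinitely many $p$, discard $E^\dag$; this is justified because any two lattices in $E^\dag$ agree at almost all primes. Otherwise find the primes where it fails, and discard $E^\dag$ if at one of them $E_p^\dag$ is not isomorphic to $E_p$ over $Q$. If $E^\dag$ survives, Lemma \ref{localglobal} shows that it contains a lattice $H$ locally isomorphic to $G$. Find one by search.

\medskip

\emph{Step 2.} The lattices in $E^\dag$ that are locally isomorphic to $G$ are those whose $p$-component lies in
\[
\mathcal O_p=\Aut_Q(E_p^\dag)H_p
\]
for every $p$. Each member of $\mathcal O_p$ occurs as such a component, by Lemma \ref{localglobal}. For $p\notin S$, the group $A^\dag(\Q_p)$ is transitive on $\mathcal O_p$.

Let $p\in S$. The stabilizer of $H_p$ is compact and open. So $A^\dag(\Q_p)$ has finitely many orbits on $\mathcal O_p$ if and only if its image in $\Aut_Q(E_p^\dag)$ is cocompact. This is expressed by the following sentence:
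\begin{quote}
there is a $z\ne0$ such that for each $b\in\Aut_Q(E_p^\dag)$ there is an $a\in A^\dag(\Q_p)$ for which $ab$ and $(ab)^{-1}$ are represented by tuples $(\phi,\log v_1,\dots,\log v_d)$ with all entries in $z\Z_p$.
\end{quote}
Test it for each $p\in S$. Lattices in $E^\dag$ that are isomorphic over $Q$ have their $p$-components in the same $A^\dag(\Q_p)$-orbit. So if the sentence fails for some $p$, then $\mathcal G$ is infinite, and we stop.

\medskip

\emph{Step 3.} Otherwise, for each $p\in S$, search for finitely many lattices whose $p$-components lie in $\mathcal O_p$ and meet all its $A^\dag(\Q_p)$-orbits. This too is a first-order condition. Patch them with $H$ in all possible ways. Every lattice in $E^\dag$ locally isomorphic to $G$ then lies in the $A^\dag(\A)$-orbit of one of the resulting lattices. Apply Lemma \ref{orbit} to each of these.

\medskip

If we never stop in Step 2, we obtain a finite list representing $\mathcal G$. When $G$ is virtually polycyclic, $N$ is finitely generated and has compact closure in $\exp\n_p$. Then $S$ is empty by (\ref{contract}), so $\mathcal G$ is finite. This completes the proof, and recovers the theorem of \cite{GPS} in effective form.

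\subsection{An infinite genus}

\begin{proof}[Proof of Theorem \ref{example}]
Let $\Lambda=\Z[1/2][\varepsilon]/(\varepsilon^2)$. For $c\in\Z[1/2]$, let
\[
G_c=\Lambda\rtimes\langle t,u\rangle,\qquad t=2(1+c\varepsilon),\quad u=1+\varepsilon,
\]
where $\langle t,u\rangle\cong\Z^2$ acts by multiplication. This is a torsion-free metabelian group of Hirsch length $4$, and it embeds in $\GL_3(\Q)$ as a group of affine maps. If $2^kc\in\Z$ with $k\geq0$, then $G_c$ is an ascending HNN extension, with stable letter $t$, of the finitely generated nilpotent group $(\Z+2^{-k}\Z\varepsilon)\rtimes\langle u\rangle$. So $G_c$ is a finitely presented $\cR$-group.

We have $\widehat{G_c}=\widehat\Lambda\rtimes\widehat\Z^2$, with $\widehat\Lambda=\prod_{p\ne2}\Z_p[\varepsilon]/(\varepsilon^2)$. Choose $z\in\widehat\Z$ whose component at every odd prime is $c$. The elements $tu^{-z}$ and $u$ form a basis of $\widehat\Z^2$, and they act on $\widehat\Lambda$ as $2$ and $1+\varepsilon$. Hence $\widehat{G_c}\cong\widehat{G_0}$.

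Suppose that $G_c\cong G_{c'}$. As $\Lambda$ is the largest $2$-divisible subgroup of each, the two acting groups are conjugate in $\GL(\Lambda\otimes\Q)$. In both, the unipotent elements form the set $1+\Z\varepsilon$, so the conjugation sends $\varepsilon$ to $\pm\varepsilon$. The elements with eigenvalue $2$ form the sets $2(1+(c+\Z)\varepsilon)$ and $2(1+(c'+\Z)\varepsilon)$. Therefore $c'\equiv\pm c\pmod\Z$. So the groups $G_{2^{-k}}$, $k\ge0$, are pairwise non-isomorphic.
\end{proof}

\section{From presentations to matrices}\label{pres}

Although an $\cR$-group need not be finitely presented, finitely many of its relations determine its finite images, and such relations can be found.

\begin{lemma}\label{relations}
Given $G=\langle g_1,\dots,g_d\rangle\in\cR$, one can find a finite set $\cW(G)$ of relators of $G$ such that every homomorphism from $G^*=\langle g_1,\dots,g_d;\cW(G)\rangle$ to a finite group factors through $G$.
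\end{lemma}

\begin{proof}
Make $G$ a lattice, using the $g_i$ as the lifts in (\ref{ext}). By Lemma \ref{formula} we find a finitely generated $L_0\le N$ that contains the $b_w$ and is dense in $\widehat N$. Let $L_1$ be generated by $L_0$ and the $g_iL_0g_i^{-1}$. Write $L^{(p)}$ for the closure of a subgroup $L$ in $\exp\n_p$.

Search for a finitely generated $L_2$ with $L_1\le L_2\le N$, a finite set $\mathcal T\subseteq G$ and an integer $l$ such that, for each $p\in S$, the groups $C_{t,p}=L_2^{(p)}\cap\exp\n_p(t)$ satisfy:
\begin{description}
\item[(1)] each element of $D_p\cap L_1^{(p)}$ is a product of $l$ elements of $\bigcup_{t\in\mathcal T}C_{t,p}$;
\item[(2)] $tC_{t,p}t^{-1}\subseteq C_{t,p}$ for all $t\in\mathcal T$.
\end{description}
These conditions are first-order. To see that they can be met, choose $\mathcal T$ so that the $\exp\n_p(t)$ generate $D_p$ for each $p\in S$. As $L_2$ and $l$ grow, the sets of products in (1) are compact, and they exhaust $D_p$ by (\ref{contract}). By Baire's theorem one of them has an interior point in $D_p$. Finitely many of its translates cover the compact set $D_p\cap L_1^{(p)}$, so a later one contains that set. Replacing each $t$ by a high power then achieves (2) without changing $C_{t,p}$.

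Let $L_3$ be generated by $L_2$ and the $tL_2t^{-1}$, $t\in\mathcal T$. Take nested generating sets for the $L_j$, and express their elements and those of $\mathcal T$ as words in the $g_i$. Let $\cW(G)$ consist of defining relations for the finitely generated nilpotent group $L_3$, together with relations expressing each of the following in the generators of $L_3$: the $w(g_1,\dots,g_d)$ for $w\in\cW_Q$; the $g_i$-conjugates of the generators of $L_0$; and the $\mathcal T$-conjugates of the generators of $L_2$.

Let $f$ be a homomorphism from $G^*$ to a finite group. It induces a homomorphism $f'$ on $L_3$, and so on $\widehat{L_3}=\prod L_3^{(p)}$. For $z\in C_{t,p}$, condition (2) and continuity give
\[
f'(t^jzt^{-j})=f(t)^jf'(z)f(t)^{-j}\qquad(j\ge0).
\]
Since $t^jzt^{-j}\to1$, we have $f'(z)=1$. By (1), $f'$ kills the kernel $\prod_{p\in S}(D_p\cap L_1^{(p)})$ of the surjection $\widehat{L_1}\to\widehat N$. So it induces a continuous homomorphism $f''$ on $\widehat N$. The identity $f''(g_izg_i^{-1})=f(g_i)f''(z)f(g_i)^{-1}$ holds for $z\in L_0$, and hence for all $z\in\widehat N$. Also $f''(b_w)=w(f(g_1),\dots,f(g_d))$. Thus $f''|_N$ and the $f(g_i)$ respect the relations that define $G$ as an extension with kernel $N$, and $f$ factors through $G$.
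\end{proof}

\begin{proposition}\label{convert}
\emph{(i)} There is a procedure which, given a finite presentation of a residually finite group $P$, stops if and only if $P\in\cR$, and then returns a faithful representation of $P$ over $\Q$.

\emph{(ii)} Given a finite presentation of a virtually soluble group $P$ of finite rank, one can find an $\cR$-group $G$, given by matrices, with $\widehat G\cong\widehat P$.
\end{proposition}

\begin{proof}
(i) Enumerate the representations of $P$ over $\Q$ with virtually soluble image $G$, together with the consequences of the relations of $P$. Stop when, for one of these representations, all of $\cW(G)$ is found to hold in $P$. We then have surjections $G^*\to P\to G$, so $\widehat P\to\widehat G$ is an isomorphism and $P\to G$ is injective. If $P\in\cR$, a faithful representation eventually passes the test.

(ii) Let $J$ be the finite residual of $P$, so that $P/J\in\cR$. It suffices to decide membership in $J$, since we can then argue as in (i), requiring only that the words in $\cW(G)$ lie in $J$.

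The group $P$ is minimax (\cite{LR} Chapter 10). By the theorem of Kropholler and Lorensen \cite{KL}, every finitely generated virtually soluble minimax group is a quotient of a virtually torsion-free, virtually soluble minimax group. Lifting the generators of $P$ and using (b), we see that $P$ is a quotient of an $\cR$-group on corresponding generators. So we can find by search an $\cR$-group $H$, with generators corresponding to those of $P$, such that $\cW(H)$ holds in $P$.

Make $H$ a lattice with kernel $N$ and quotient $Q$. Let $Z$ be the normal closure in $H$ of the relators of $P$. By Lemma \ref{relations}, a word lies in $J$ if and only if its value $g\in H$ lies in the closure of $Z$ in the profinite topology. This closure is $\bigcap_lZN^l$.

Adjoin conjugates to the normal generators of $Z$ until the images of the resulting elements $z_1,\dots,z_s$ generate $ZN/N\le Q$. Compute defining relations for $ZN/N$ on these generators, and relations expressing their conjugates by the generators of $Q$ and their inverses. Evaluated in $H$, these give normal generators for $Z\cap N$. Indeed they lie in $Z\cap N$, and modulo them $\langle z_1,\dots,z_s\rangle$ is normal and isomorphic to $ZN/N$.

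If $g\notin ZN$, the answer is no. Otherwise multiply $g$ by an element of $Z$ so that $g\in N$. Then $g\in\bigcap_lZN^l$ if and only if $g$ lies in the closure of $Z\cap N$ in $\widehat N$. Lemma \ref{formula} and Ax's theorem decide this.
\end{proof}

This completes the proofs of Theorems \ref{profiso}--\ref{genus} for groups given by presentations.

\begin{corollary}\label{onesided}
Given $G\in\cR$ and a finite presentation of an arbitrary residually finite group $P$, one can decide whether $\widehat P\cong\widehat G$, and whether $P\cong G$.
\end{corollary}

\begin{proof}
Run the procedure of Proposition \ref{convert}(i), and at the same time look for a finite image of $P$ that is not an image of $G^*$. If $P\in\cR$ the first process stops. If $P\notin\cR$ the second stops, by (c). When the first stops we apply Theorems \ref{profiso} and \ref{iso}; when the second stops, both answers are no.
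\end{proof}

\end{document}
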